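\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\operatorname{err}}
\newcommand{\cost}{\operatorname{cost}}

\title{An exact criterion for uniqueness and stability of quadratic BSDEs,\\ with applications to their numerical simulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
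\maketitle

\begin{abstract}
We determine which scalar BSDEs with a smooth coefficient of quadratic growth are well posed for bounded terminal values. To the coefficient we attach a second-order ordinary differential equation. Uniqueness, comparison and stability each hold if and only if this equation has no conjugate points, and if and only if a change of scale makes the coefficient monotone in $y$ on any given compact interval. Up to a change of scale, Kobylanski's sufficient condition for uniqueness is therefore necessary. When the criterion fails, as it does for $g=yz_1^2$ in dimension two, all terminal values in an open subset of $\mathbb L^\infty$ have several bounded solutions.

For autonomous coefficients that are homogeneous at infinity, the same criterion decides whether the equation suffers from the curse of dimensionality. Let the terminal value be a bounded Lipschitz function of a $d$-dimensional Brownian motion at $k$ dates. Without conjugate points, accuracy $\eps$ costs at most $(kd/\eps)^{C\log\log(1/\eps)}$ operations, and the iterated logarithm cannot be removed in general. With conjugate points, every algorithm needs $e^{ck}$ evaluations to reach a fixed accuracy.
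\end{abstract}

\section{Introduction}

The theory of nonlinear backward stochastic differential equations (BSDEs) starts with the theorem of Pardoux and Peng \cite{PP} for Lipschitz coefficients. Utility maximization, risk-sensitive control and dynamic risk measures lead to equations
\begin{equation}\label{bsde}
-dY_t=g(X_t,Y_t,Z_t)\,dt-Z_t\cdot dW_t,\qquad Y_T=\xi,
\end{equation}
where $X$ is a given factor process and $g$ grows quadratically in $z$. Existence for these equations is well understood. Kobylanski \cite{Ko} proved it for bounded $\xi$, and Briand and Hu \cite{BH06} under exponential moments. Barrieu and El Karoui \cite{BEK} derived it from a monotone stability theorem for quadratic semimartingales, which uses nothing but the growth of $g$ and its continuity.

Uniqueness is less well understood, even for bounded solutions and smooth coefficients. If $g$ is of order $|z|^2$, the natural bounds on its derivatives are
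\begin{equation}\label{natural}
|g_z|\le C(1+|z|),\qquad |g_y|\le C(1+|z|^2).
\end{equation}
Kobylanski's comparison theorem, whose method comes from Barles and Murat \cite{BM}, requires in addition that
\begin{equation}\label{kob}
g_y\le C_\eta+\eta|z|^2\qquad\text{for every }\eta>0 .
\end{equation}
Later results also keep the dependence on $y$ from acting freely at the quadratic order. They assume a Lipschitz or one-sided condition in $y$ \cite{BE,BH08,DHR,FHT}, subquadratic growth of $g_y$ \cite{BC}, small data \cite{Te}, or a quadratic term $f(y)|z|^2$ that a change of variable removes \cite{BEO}. On the negative side, bounded solutions can be nonunique for superquadratic coefficients \cite{DHB} and for quadratic systems; see Wang \cite{Wa} for a recent example. To our knowledge it was not known whether \eqref{natural} implies uniqueness for a scalar equation.

We show that it does not, and we find the exact condition. For $x$ in the range of the factor, consider the ordinary differential equation
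\begin{equation}\label{ode0}
h''(y)+\limsup_{|z|\to\infty}\frac{2}{|z|^2}\Big[(z\cdot g_z-g)(x,y,z)\,h'(y)+g_y(x,y,z)\,h(y)\Big]=0 .
\end{equation}
Our main result, Theorem \ref{main}, states that bounded solutions are unique for every $\xi$ if and only if no solution of \eqref{ode0} is strictly positive between two of its zeros. The same condition is equivalent to the comparison theorem, and to stability without any monotonicity of the approximating sequence. It is also equivalent to the existence of a scale in which $g_y$ is bounded above. When it fails, nonuniqueness survives all small bounded perturbations of a suitable terminal value.

For instance, let $g=\frac12\gamma(y)|Pz|^2$, where $P$ is an orthogonal projection. This is the incomplete market equation of \cite[Section 5.1]{BEK} with a risk aversion that depends on the level. If $P$ is the identity, it is always well posed. If $P$ is a proper nonzero projection, it is well posed exactly when $\gamma$ is nonincreasing.

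Section \ref{s2} sets the framework, Section \ref{s3} studies \eqref{ode0}, and Section \ref{s4} proves the criterion. Sufficiency follows the change of variable idea of \cite{BM,Ko} and the BMO linearization of Hu, Imkeller and M\"uller \cite{HIM}. For necessity we take the forward point of view of \cite{BEK}: we choose $Z$ first, so as to make the solution unstable, and define the terminal value afterwards. Monotone stability then supplies a second solution. The alternative between positive supersolutions and conjugate points is classical for linear equations \cite[Chapter XI]{Ha}, and is related to the half-eigenvalues of Lions \cite{Li}. Kendall's work on manifold-valued martingales \cite{Ke} is an earlier instance of a geometric condition that governs uniqueness.

Section \ref{s5} turns to numerical simulation, one of the applications proposed in \cite{BEK}. Time discretization of Markovian quadratic BSDEs is analysed in \cite{IdR,Ri,CR}. Polynomial cost in high dimension is known for classes of Markovian Lipschitz equations \cite{HJK,NNW}. We treat path-dependent quadratic equations with data of any size, and find in Theorem \ref{num} that conjugate points separate almost polynomial cost from exponential cost.

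The upper bound combines Newton's method with nested sampling as in \cite{KMN}. Newton's method and policy iteration are studied for related equations in \cite{TT,PT,GGKTZ}. The exponential lower bound shows that an unstable BSDE corrects the errors of a broadcast process on a tree \cite{EKPS}. The optimality of the upper bound rests on a recursion similar to that of Bernstein and Vazirani \cite{BV}, and on a variant of the moment matching method of \cite{LNS}.

\section{Quadratic BSDEs with natural growth}\label{s2}

\subsection{Definition of the equations}

Let $W$ be a $d$-dimensional Brownian motion on $[0,T]$, with augmented filtration $(\cF_t)$. We write $\E_t=\E[\,\cdot\,|\cF_t]$ and $\br z=1+|z|$, where $|\cdot|$ is the Euclidean norm.

The factor $X$ is a bounded It\^o process with values in a Euclidean space, $dX_t=\mu_t\,dt+\sigma_t\,dW_t$, where $\mu$ and $\sigma$ are bounded and predictable. We denote by $E$ the smallest closed set that almost surely contains its path. Time may be one of the coordinates of $X$. The equation is \emph{autonomous} when $E$ is a point. The terminal value is an arbitrary bounded $\cF_T$-measurable variable. Throughout, a \emph{solution} of \eqref{bsde} is a solution with $Y$ bounded.

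\begin{definition}[Natural growth]\label{def}
A coefficient $g:E\times\R\times\R^d\to\R$, of class $C^1$ in $(y,z)$, has \emph{natural growth} if $|g(x,y,0)|\le K(1+|y|)$ and if, for each compact interval $I$, there is a constant $K_I$ such that on $E\times I\times\R^d$:
\begin{itemize}
\item[(a)] the functions $g/\br z^2$, $g_y/\br z^2$ and $g_z/\br z$ are bounded by $K_I$ and are $K_I$-Lipschitz in $(x,y)$;
\item[(b)] $g_z$ is $K_I$-Lipschitz in $z$.
\end{itemize}
\end{definition}

All coefficients below have natural growth.

\medskip\noindent\emph{Comments.} (i) Any polynomial of degree two in $z$ with smooth coefficients is allowed, provided its constant term grows linearly in $y$. So is the squared distance from $z$ to a closed convex set. No convexity of $g$ is assumed.

(ii) For $y,y'\in I$, changing first $y$ and then $z$ gives
\begin{equation}\label{taylor}
\big|g(x,y',z')-g-g_y\,(y'-y)-g_z\cdot(z'-z)\big|\le K_I\big(\br z|y'-y|+|z'-z|\big)^2,
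\end{equation}
where $g$, $g_y$ and $g_z$ are evaluated at $(x,y,z)$.

(iii) To \emph{truncate} $g$ means to replace it by $g(x,\chi(y),z)$. Here $\chi$ is smooth, constant near $\pm\infty$, equal to the identity on a given interval, and $0\le\chi'\le1$. Conditions (a) and (b) then hold with one constant on all of $\R$.

\subsection{Linear equations and a priori estimates}

For a progressively measurable process $V$, set
\[
\|V\|_*^2=\sup_t\Big\|\E_t\int_t^T|V_s|^2ds\Big\|_\infty .
\]
The supremum is unchanged if $t$ ranges over stopping times. If $\|\beta\|_*<\infty$, the stochastic exponential $\mathcal E$ of $\int\beta\cdot dW$ is the density process of a probability $\Q\sim\PP$ \cite[Theorem 2.3]{Ka}, under which $W^\Q=W-\int\beta\,dt$ is a Brownian motion. We write $\|\cdot\|_{*,\Q}$ for the corresponding norm.

\begin{lemma}\label{lin}
Let $\|\beta\|_*\le B$. There are $q\in[2,\infty)$ and $C$, depending only on $B$ and $T$, with the following properties.
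\begin{itemize}
\item[(i)] $\E^\Q_t|F|\le C(\E_t|F|^q)^{1/q}$ for every random variable $F$.
\item[(ii)] $C^{-1}\|V\|_*\le\|V\|_{*,\Q}\le C\|V\|_*$.
\item[(iii)] Let $-dU=(\alpha U+\beta\cdot V+r)\,dt-V\cdot dW$. Suppose that $\Gamma_{t,s}=\exp\int_t^s\alpha_u\,du$ is bounded for $t\le s$, and that $\sup|U|+\int|r|\,dt$ is $\Q$-integrable. Then
\begin{equation}\label{rep}
U_t=\E^\Q_t\Big[\Gamma_{t,T}U_T+\int_t^T\Gamma_{t,s}r_s\,ds\Big].
\end{equation}
If moreover $\alpha\le B$, then $\|U\|_\infty+\|V\|_*\le C\big(\|U_T\|_\infty+\||r|^{1/2}\|_*^2\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) This follows from the reverse H\"older inequality for $\mathcal E$ \cite[Theorem 3.1]{Ka}.

(ii) This is also classical. We need it later in an enlarged filtration, so we give a proof that is valid in any filtration. Let $A=\int|V|^2dt$ and $v=\|V\|_*^2\in(0,\infty)$. Given $\cF_\tau$, Markov's inequality shows that with probability at least $1/2$ both
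\[
A_T-A_\tau<4v\qquad\text{and}\qquad\log(\mathcal E_T/\mathcal E_\tau)\ge-4B-2B^2
\]
hold. Hence $\Q(A_T-A_\tau<4v\,|\,\cF_\tau)\ge c:=\frac12e^{-4B-2B^2}$. Restarting each time $A$ has grown by $4v$ gives $\|V\|_{*,\Q}^2\le4v/c$. The case $V=\beta$ allows us to exchange $\PP$ and $\Q$.

(iii) It\^o's formula for $\Gamma U$ gives \eqref{rep}, and with (ii) the bound on $U$. It\^o's formula for $U^2$ gives
\[
\E_t^\Q\int_t^T|V|^2ds\le(1+2BT)\|U\|_\infty^2+2\|U\|_\infty\,\E^\Q_t\int_t^T|r|\,ds ,
\]
and (ii) concludes.
\end{proof}

To \emph{linearize} a difference means to write
\[
g(x,y,z)-g(x,y',z')=\alpha\,(y-y')+\beta\cdot(z-z'),
\]
where $\alpha$ is the difference quotient in $y$ at the point $z$. For bounded $y,y'$ we have $|\alpha|\le C\br z^2$ and $|\beta|\le C(\br z+\br{z'})$.

\subsubsection*{Subsolutions and monotone stability}

The \emph{defect} of an It\^o process $Y$ is the process $D$ such that
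\[
dY=\big(D-g(X,Y,Z)\big)dt+Z\cdot dW .
\]
Suppose that $Y$ is bounded and that $\|Z\|_*$ and $\||D|^{1/2}\|_*$ are finite. We call $Y$ a \emph{subsolution} if $D\ge0$, and a \emph{supersolution} if $D\le0$.

We use two known results. First, a predictable coefficient that is continuous in $(y,z)$ and bounded by $C\br z^2$ admits a solution for every bounded $\xi$ \cite[Theorem 2.3]{Ko}. Second, let such coefficients $g_n$, with a common $C$, converge locally uniformly to $g$. If solutions $Y^n$ with terminal value $\xi$ form a monotone and uniformly bounded sequence, their limit is a solution for $g$. This is monotone stability; see \cite[Proposition 2.4]{Ko} and \cite[Theorem 4.7]{BEK}.

\begin{lemma}\label{apriori}
\emph{(i)} Every solution satisfies $\|Y\|_\infty\le(\|\xi\|_\infty+KT)e^{KT}$. The norm $\|Z\|_*$ is bounded in terms of $\|Y\|_\infty$, $T$ and the constants of Definition \ref{def}. This second bound also holds for solutions defined up to a stopping time.

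\emph{(ii)} Let $Y'$ be a subsolution on $[t_0,T]$ with $Y'_T\le\xi$. Then \eqref{bsde} has a solution $Y$ with $Y\ge Y'$ on $[t_0,T]$. The symmetric statement holds for supersolutions.
\end{lemma}

\begin{proof}
(i) For $\lambda$ large, the drift of $e^{\lambda Y}$ is at least $e^{\lambda Y}(|Z|^2-C)$, which bounds $\|Z\|_*$. Then write $g(X,Y,Z)=g(X,Y,0)+\beta\cdot Z$ and use \eqref{rep} and Gronwall's lemma.

(ii) Truncate $g$ outside a symmetric interval that contains the range of $Y'$ and the range allowed by (i). Since $|\chi(y)|\le|y|$, the solutions are unchanged. Set
\[
g_n(x,y,z)=\sup_u\{g(x,u,z)-n|y-u|\}.
\]
These coefficients decrease to $g$, and equal $g$ as soon as $n\ge C\br z^2$. They are $n$-Lipschitz in $y$, and they keep the growth of $g$ and its local Lipschitz bound in $z$. Let $Y^n$ be a solution for $(g_n,\xi)$. As in (i), the $Y^n$ are uniformly bounded. Linearizing $g_n$ gives a bounded $\alpha$, so \eqref{rep} yields $Y^n\ge Y^{n+1}$ on $[0,T]$ and $Y^n\ge Y'$ on $[t_0,T]$. Monotone stability concludes.
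\end{proof}

\section{Changes of scale and conjugate points}\label{s3}

\subsection{Deformations and changes of scale}

For a smooth function $h$ of $y$, define
\begin{equation}\label{L}
\cL h(x,y,z)=\tfrac12|z|^2h''(y)+(z\cdot g_z-g)\,h'(y)+g_y\,h(y).
\end{equation}
If $h$ also depends on $x$, the primes denote derivatives in $y$. By Definition \ref{def}, the function $\cL h/\br z^2$ is Lipschitz in $(x,y)\in E\times I$, uniformly in $z$.

A \emph{scale} on a compact interval $I$ is a function $\varphi(x,y)$, smooth near $E\times I$, with $\varphi_y>0$. Let $Y$ be an $I$-valued solution. Then $\tilde Y=\varphi(X,Y)$ and $\tilde Z=\varphi_yZ+\sigma^\top\varphi_x$ solve the BSDE with coefficient
\begin{equation}\label{gt}
\tilde g_t(\tilde y,\tilde z)=\varphi_y\,g-\tfrac12\varphi_{yy}|z|^2-z\cdot\sigma_t^\top\varphi_{xy}-\mu_t\cdot\varphi_x-\tfrac12\operatorname{tr}(\sigma_t\sigma_t^\top\varphi_{xx}).
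\end{equation}
The right-hand side is evaluated at $x=X_t$ and at the point $(y,z)$ corresponding to $(\tilde y,\tilde z)$. The scale is \emph{monotone} if $\partial_{\tilde y}\tilde g$ is bounded above by a constant.

The operator $\cL$ appears in two different computations, and the criterion rests on this coincidence.

\begin{lemma}\label{two}
Let $I$ be a compact interval. The estimates below are uniform on $E\times I\times\R^d$.
\begin{itemize}
\item[(i)] If $Y$ is a solution and $|\theta|\le1$, the defect of $Y+\theta h(Y)$ is $D_\theta(X,Y,Z)$, where
\begin{align*}
D_\theta(x,y,z)&=g\big(x,y+\theta h,(1+\theta h')z\big)-(1+\theta h')\,g(x,y,z)+\tfrac\theta2h''|z|^2\\
&=\theta\,\cL h+O(\theta^2\br z^2).
\end{align*}
\item[(ii)] If $\varphi$ is a scale and $h=1/\varphi_y$, then $\partial_{\tilde y}\tilde g=\cL h/h+O(\br z)$ and $\partial_{\tilde z}\tilde g=O(\br z)$.
\end{itemize}
\end{lemma}

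\begin{proof}
(i) Use It\^o's formula and \eqref{taylor}.

(ii) Since $z=h(\tilde z-\sigma^\top\varphi_x)$, we have
\[
\partial_{\tilde z}=h\,\partial_z,\qquad\partial_{\tilde y}=h\,\partial_y+(h'z-h^2\sigma^\top\varphi_{xy})\cdot\partial_z .
\]
The last three terms of \eqref{gt} contribute $O(\br z)$, and so does the bounded part of the vector multiplying $\partial_z$. What remains is
\[
(h\,\partial_y+h'z\cdot\partial_z)\Big(\frac gh+\frac{h'}{2h^2}|z|^2\Big)=g_y+\frac{h'}h(z\cdot g_z-g)+\frac{h''}{2h}|z|^2=\frac{\cL h}h .\qedhere
\]
\end{proof}

\subsection{Conjugate points}

Set
\[
\cH(x,y,u,p)=\limsup_{|z|\to\infty}\frac2{|z|^2}\big[(z\cdot g_z-g)\,p+g_y\,u\big].
\]
This function is continuous, and it is Lipschitz in $(u,p)$ locally uniformly in $y$. Hence, for fixed $x$, the Cauchy problem for
\begin{equation}\label{ode}
h''+\cH(x,y,h,h')=0
\end{equation}
is globally well posed. The left-hand side of \eqref{ode} equals $2\limsup_{|z|\to\infty}\cL h/\br z^2$.

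\begin{definition}[Conjugate points]
Two numbers $a<b$ are \emph{conjugate at} $x\in E$ if \eqref{ode} has a solution that vanishes at $a$ and $b$ and is strictly positive in between. We say that $g$ \emph{has no conjugate points} if there is no such pair at any $x\in E$.
\end{definition}

\noindent\emph{Comments.} (i) The function $\cH$ is positively homogeneous in $(u,p)$. So it is enough to start from $h(a)=0$, $h'(a)=1$ and see whether $h$ returns to zero.

(ii) Under \eqref{kob} this solution satisfies $h''\ge-C|h'|$ locally, as long as $h\ge0$. Thus $h'$ stays positive and there are no conjugate points.

\begin{lemma}\label{alt}
Let $x_0\in E$.
\begin{itemize}
\item[(i)] Suppose that \eqref{ode} at $x_0$ has a solution which is strictly positive on a compact interval $I$. This holds for every $I$ if there are no conjugate points at $x_0$. Then there are a smooth $h>0$ on $I$ and constants $\kappa,\rho,C>0$ such that
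\[
\cL h(x,y,z)\le C-\kappa\br z^2\qquad\text{for }|x-x_0|\le\rho,\ y\in I,\ z\in\R^d .
\]
\item[(ii)] Suppose that $a_0<b_0$ are conjugate at $x_0$. Then there are $a<b$, arbitrarily close to $a_0$ and $b_0$, a constant $\kappa>0$ and a function $h\in C_b^\infty(\R)$, with $h>0$ on $(a,b)$ and $h\le0$ elsewhere, such that
\[
\limsup_{|z|\to\infty}\frac{\cL h(x_0,y,z)}{\br z^2}\ge3\kappa\qquad\text{for }y\in[a,b].
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Without conjugate points, the solution started from $(h,h')=(0,1)$ to the left of $I$ is strictly positive on $I$.

Given a strictly positive solution on $I$, keep its initial data and replace the right-hand side of \eqref{ode} by a small negative constant. The new solution is still strictly positive on $I$. A polynomial $h$ that is close to it in $C^2(I)$ satisfies $h>0$ and $\limsup\cL h/\br z^2\le-3\kappa$ on $\{x_0\}\times I$, for some $\kappa>0$. Apply this at the points of a fine finite net of $I$, and use the uniform Lipschitz property of $\cL h/\br z^2$. We get $\cL h\le-\kappa\br z^2$ for $|z|$ large, $x$ near $x_0$ and all $y\in I$.

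(ii) The zeros $a_0$ and $b_0$ are simple, by uniqueness for the Cauchy problem. Replace the right-hand side of \eqref{ode} by a small positive constant, and approximate the new solution by a polynomial in $C^2([a_0-1,b_0+1])$. This polynomial has simple zeros $a,b$ near $a_0,b_0$, is positive between them, and satisfies $h''+\cH>0$ on $[a,b]$. It remains to modify it outside $[a,b]$.
\end{proof}

\section{Uniqueness and stability results}\label{s4}

\subsection{Characterization of well-posed equations}

\begin{theorem}\label{main}
Let $g$ have natural growth. The following are equivalent.
\begin{itemize}
\item[(a)] $g$ has no conjugate points.
\item[(b)] Every compact interval admits a monotone scale.
\item[(c)] \emph{(Comparison.)} If two solutions satisfy $Y_T\le Y'_T$, then $Y\le Y'$.
\item[(d)] \emph{(Stability.)} Let $(Y^n,Z^n)$ and $(Y,Z)$ be solutions. If the $Y^n_T$ are uniformly bounded and converge to $Y_T$ in probability, then
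\[
\sup_t|Y^n_t-Y_t|+\int_0^T|Z^n_t-Z_t|^2dt\longrightarrow0\qquad\text{in }\mathbb L^p\text{ for every }p<\infty .
\]
\item[(e)] \emph{(Uniqueness.)} For every bounded $\xi$, equation \eqref{bsde} has exactly one solution.
\end{itemize}
If these properties fail, there is a nonempty open subset of $\mathbb L^\infty(\cF_T)$ each of whose elements is the terminal value of at least two solutions.
\end{theorem}

\begin{proof}
(a)$\Rightarrow$(b). Cover $E$ by finitely many of the balls given by Lemma \ref{alt}(i), with associated functions $h_i$. Let $(\vartheta_i)$ be a smooth partition of unity subordinate to these balls, and set $h(x,y)=\sum_i\vartheta_i(x)h_i(y)$. Then $h>0$ on $E\times I$. Since $\cL$ is linear and involves no derivative in $x$, we have $\cL h\le C-\kappa\br z^2$ there. By Lemma \ref{two}(ii), the scale $\varphi(x,y)=\int_{\min I}^ydu/h(x,u)$ is monotone.

(b)$\Rightarrow$(c),(d). By Lemma \ref{apriori}(i), all the solutions involved take values in one compact interval, and their $\|Z\|_*$ are uniformly bounded. Take a monotone scale $\varphi$ on this interval. For two solutions $Y$ and $Y'$, the process $U=\varphi(X,Y)-\varphi(X,Y')$ has the sign of $Y-Y'$ and comparable size. Linearizing $\tilde g$ gives $\alpha\le C$ and $\|\beta\|_*\le C$. Lemma \ref{lin} then yields
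\begin{equation}\label{stab}
(Y_t-Y_t')^+\le C\Big(\E_t\big[\big((Y_T-Y'_T)^+\big)^q\big]\Big)^{1/q}.
\end{equation}
This proves (c). With Doob's inequality it also proves the convergence of $Y^n$ in (d). Next, by It\^o's formula,
\[
\E\int_0^T|Z^n-Z|^2dt\le\E|Y^n_T-Y_T|^2+C\,\E\Big[\sup_t|Y_t^n-Y_t|\int_0^T\big(\br{Z^n}^2+\br Z^2\big)dt\Big].
\]
The last integral is bounded in every $\mathbb L^p$, by the energy inequality $\E(\int|V|^2dt)^j\le j!\,\|V\|_*^{2j}$. So the left-hand side tends to zero, and (d) follows by interpolation.

Each of (c) and (d) implies (e), since a solution exists by truncation and Lemma \ref{apriori}(i). Finally, Proposition \ref{nonuniq} below proves (e)$\Rightarrow$(a) and the last assertion.
\end{proof}

\subsection{Forward construction of an unstable solution}

\begin{proposition}\label{nonuniq}
Suppose that $g$ has conjugate points. There are $\xi\in\mathbb L^\infty$ and $\eta>0$ such that every $\xi'$ with $\|\xi'-\xi\|_\infty\le\eta$ is the terminal value of two different solutions.
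\end{proposition}

\begin{proof}
Take $x_0$, $I=[a,b]$, $h$ and $\kappa$ from Lemma \ref{alt}(ii). By the uniform Lipschitz property of $\cL h/\br z^2$, there is $\rho>0$ with the following property. For every $y\in I$ and every $N$ there is a vector $z(y,N)$ of norm at least $N$ such that
\begin{equation}\label{bad}
\cL h\big(x',y',z(y,N)\big)\ge\kappa\br{z(y,N)}^2\qquad\text{if }|x'-x_0|\le\rho,\ y'\in I,\ |y'-y|\le2\rho .
\end{equation}
Fix a finite $\rho$-net of $I$. We build $Y$ by solving
\begin{equation}\label{fw}
dY_t=-g(X_t,Y_t,Z_t)\,dt+Z_t\cdot dW_t
\end{equation}
forward in time, for a piecewise constant $Z$.

(i) \emph{Starting point.} By the definition of $E$ and the continuity of $X$, there is $t_0<T$ with $\PP(|X_{t_0}-x_0|<\rho/2)>0$. Take $Z=0$ on $[0,t_0]$. Then \eqref{fw} is an ordinary differential equation with linear growth, and its flow is almost surely a homeomorphism of $\R$. Hence, for some rational $Y_0$, the event
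\[
A=\{|X_{t_0}-x_0|<\rho/2,\ Y_{t_0}\in(a,b)\}
\]
has positive probability. Outside $A$ we keep $Z=0$ until $T$.

(ii) \emph{Choice of $Z$ on $A$.} Let $\tau_0=t_0$. For $j\ge1$, let $\tau_j$ be the first time after $t_0$ at which $|X-x_0|\ge\rho(1-2^{-j})$, capped at $T-2^{-j}(T-t_0)$. On $A$ these times increase strictly. Choose constants $N_j$ with
\[
\PP\big(A\cap\{N_j^2(\tau_{j+1}-\tau_j)<1\}\big)\le2^{-j}.
\]
On $(\tau_j,\tau_{j+1}]$ proceed as follows. Pick a net point $y$ nearest to the current value of $Y$, use $Z=z(y,N_j)$ until $Y$ has moved by $\rho$, and repeat. Stop at the first time $\tau$ at which $Y$ reaches $a$ or $b$. On each $(\tau_j,\tau_{j+1}]$ the coefficients of \eqref{fw} are bounded, so the switching times do not accumulate.

By Lemma \ref{apriori}(i), $\E[\mathbf 1_A\int_{t_0}^{\tau\wedge\tau_j}|Z|^2dt]$ is bounded uniformly in $j$. By the Borel--Cantelli lemma, the integral tends to infinity almost surely on $A\cap\{\tau>\tau_j\text{ for all }j\}$. This event is therefore null, and $\tau<T$ almost surely on $A$. After $\tau$ we take $Z=0$.

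The process $Y$ is bounded, so it is a solution with terminal value $\xi:=Y_T$. By \eqref{bad},
\begin{equation}\label{active}
\cL h(X_t,Y_t,Z_t)\ge\kappa\br{Z_t}^2\qquad\text{on }A,\ t_0<t\le\tau .
\end{equation}

(iii) \emph{A subsolution above a supersolution.} On $[t_0,T]$ set
\[
Y^\pm_t=Y_t\pm\theta\,\mathbf 1_A\,h(Y_{t\wedge\tau})\mp\eta_t,\qquad\eta_t=\eta\, e^{C_0(T-t)} .
\]
Here $C_0$ is a Lipschitz constant of $g(x,\cdot,0)$ on the $1$-neighbourhood of the range of $Y$, and $\eta$ is small enough that $\eta_t\le1$. Since $h(a)=h(b)=0$, we have $Y_T^\pm=\xi\mp\eta$.

Let $D^\pm$ be the defects. Off the set in \eqref{active} we have $Z=0$ and $Y^\pm=Y\mp\eta_t$, so $\pm D^\pm\ge0$ by the choice of $C_0$. On that set, Lemma \ref{two}(i) gives
\[
\pm D^\pm\ge(\kappa\theta-C\theta^2-C\eta)\br Z^2 .
\]
Choose $\theta>0$ small, and then $\eta$ small. Then $Y^+$ is a subsolution and $Y^-$ is a supersolution. On $A$,
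\[
Y^+_{t_0}-Y^-_{t_0}=2\theta h(Y_{t_0})-2\eta_{t_0},
\]
which is strictly positive with positive probability if $\eta$ is small enough.

If $\|\xi'-\xi\|_\infty\le\eta$, then $Y^+_T\le\xi'\le Y_T^-$. Lemma \ref{apriori}(ii) gives one solution above $Y^+$ and one below $Y^-$, both with terminal value $\xi'$. They differ at time $t_0$.
\end{proof}

The same proof treats coefficients with no regularity in time or in $\omega$.

\begin{corollary}
Let $E$ be compact and let $g$ have natural growth. Uniqueness holds for all bounded $\xi$ and all predictable $E$-valued processes $X$ if and only if the equation $h''+\max_{x\in E}\cH(x,y,h,h')=0$ has no conjugate points.
\end{corollary}

\begin{proof}
The results of Section \ref{s2} use no regularity of $X$. The proof of Lemma \ref{alt} applies to $\max_x\cH$. Without conjugate points it gives a function $h$ independent of $x$, so the monotone scale does not involve $X$ and \eqref{stab} holds. With conjugate points, repeat the proof of Proposition \ref{nonuniq} with $t_0=0$ and $\tau_j=T(1-2^{-j})$. At each switching time, choose the value of $X$ together with that of $Z$, so that \eqref{active} holds.
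\end{proof}

\subsection{A canonical example: level-dependent risk aversion}

\begin{corollary}\label{ex}
Let $g(y,z)=\frac12\gamma(y)|Pz|^2$, where $\gamma\in C^2(\R)$ and $P\ne0$ is an orthogonal projection of $\R^d$.
\begin{itemize}
\item[(i)] If $P$ is the identity, properties (a)--(e) hold.
\item[(ii)] Otherwise they hold if and only if $\gamma$ is nonincreasing.
\item[(iii)] Let $d\ge2$ and $g=yz_1^2$. The solution is unique whenever $\|\xi\|_\infty<\sqrt2$. For every $r>\sqrt2$, some two-valued $\xi$ with $\|\xi\|_\infty<r$ has several solutions.
\end{itemize}
\end{corollary}

\begin{proof}
(i) The scale with $\varphi'=\exp\int\gamma$ gives $\tilde g=0$.

(ii) If $\gamma'\le0$, the identity is a monotone scale. Conversely, equation \eqref{ode} reads
\[
h''+\big((\gamma h)'\big)^+=0 .
\]
Without conjugate points it has a solution $h_n>0$ on $[-n,n]$ with $h_n(0)=1$. Both $h_n'$ and $h_n'+\gamma h_n$ are nonincreasing. Concavity and positivity force $h_n\to1$ and $h_n'\to0$ locally uniformly. So $\gamma=\lim(h_n'+\gamma h_n)$ is nonincreasing.

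(iii) Here $\gamma=2y$, and \eqref{ode} has the solution
\[
h(y)=e^{-y^2}\quad\text{for }|y|\le1/\sqrt2,\qquad h(y)=\sqrt{2/e}\,\big(\sqrt2-|y|\big)\quad\text{otherwise}.
\]
It is strictly positive on $(-\sqrt2,\sqrt2)$. By Lemmas \ref{alt}(i) and \ref{two}(ii), each compact subinterval has a monotone scale. Since $|Y|\le\|\xi\|_\infty$, inequality \eqref{stab} gives uniqueness. The points $\pm\sqrt2$ are conjugate. In Proposition \ref{nonuniq} we may take $t_0=0$ and $A=\Omega$, and then $\xi\in\{a,b\}$, with $a,b$ as close to $\mp\sqrt2$ as we wish.
\end{proof}

\section{Numerical simulation of quadratic BSDEs}\label{s5}

\subsection{The cost of computing a solution}

In this section $T=1$ and $g=g(y,z)$ is autonomous. Let $\mathcal C_k(R)$ be the set of claims
\[
\xi=\Phi(W_{1/k},W_{2/k},\dots,W_1),\qquad|\Phi|\le R,\qquad|\Phi(w)-\Phi(w')|\le k^2\max_j|w_j-w_j'| .
\]
The Lipschitz constant is allowed to grow with the number of dates, so the quadratic growth of $g$ cannot be cut off at a fixed level.

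An algorithm knows $g$, and learns about $\Phi$ by evaluating it at points of its choice, adaptively and at random. We count one unit for each evaluation of $\Phi$, of $g$ and its first derivatives, or of a fixed smooth function of one variable, and for each arithmetic operation or Gaussian variable. Let $\cost(k,R,\eps)$ be the least worst-case cost of an algorithm with the following property: for every $\xi\in\mathcal C_k(R)$, with probability at least $2/3$, its output is within $\eps$ of the initial value of \emph{some} solution. The lower bounds count only evaluations of $\Phi$.

\begin{theorem}\label{num}
Let $g$ be autonomous, with natural growth.
\begin{itemize}
\item[(i)] If $g$ has no conjugate points, then for each $R$ there is $C$ such that
\[
\cost(k,R,\eps)\le(kd/\eps)^{C\log\log(1/\eps)}\qquad\text{for }k\ge1,\ \eps\le1/16 .
\]
If $g_y\le K$, then $C$ depends only on $R$, $K$ and the constants of Definition \ref{def}, and not on $d$.
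\item[(ii)] Suppose that $g$ has conjugate points and that $\lambda^{-2}g(y,\lambda z)$ converges pointwise as $\lambda\to\infty$. Then there are $R,\eps,c>0$ such that $\cost(k,R,\eps)\ge e^{ck}$ for all large $k$.
\item[(iii)] Let $g(z)=\frac12|z^+|^2=\frac12\sum_i(z_i^+)^2$. There are absolute constants $c,\eps_0>0$ such that
\[
\cost(d^3,1,\eps)\ge d^{\,c\log\log(1/\eps)}\qquad\text{for }1/d\le\eps\le\eps_0 .
\]
\end{itemize}
\end{theorem}

For coefficients that are homogeneous at infinity, we can thus add a sixth item to Theorem \ref{main}: at each fixed accuracy and for each $R$, the cost is polynomial in $k$.

The coefficient in (iii) arises from exponential utility under a sign constraint on the portfolio \cite{HIM}. For it, (i) and (iii) give the exact order $d^{\,\Theta(\log\log(1/\eps))}$. In particular, no algorithm is polynomial in $d$ and $1/\eps$ jointly.

\subsection{Newton's method in the BMO norm}

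We prove Theorem \ref{num}(i). Apply a monotone scale on an interval that contains the range of all solutions in its interior. The new coefficient is $g(y,h\tilde z)/h+\frac12h'|\tilde z|^2$, and it again satisfies conditions (a) and (b) of Definition \ref{def}. If $g_y\le K$, no change of scale is needed. After truncation we may therefore assume, for some $K\ge1$, that:
\begin{itemize}
\item conditions (a) and (b) hold on all of $\R$ with constant $K$, and $g_y\le K$;
\item $|\Phi|\le K$, and $\Phi$ is $Kk^2$-Lipschitz.
\end{itemize}
The same is then true of $(\lambda g,\lambda\Phi)$ for $0\le\lambda\le1$. In this subsection constants depend only on $K$. We have $|Y|\le2K$ and $\|Z\|_*\le C$.

Let $\Lambda=e^KKk^2$. Let $1/H$ be a multiple of $k$, and put $\Delta=H^2$ and $t_i=i\Delta$. A \emph{step process} is an adapted process that is constant on each $[t_i,t_{i+1})$.

\begin{lemma}\label{reg}
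We have $|Z|\le\Lambda$, and there is a step process $Z^\Delta$ with $\|Z-Z^\Delta\|_*\le C\Lambda^2\Delta^{1/4}$.
\end{lemma}

\begin{proof}
The bound on $Z$ is obtained in the usual way (compare \cite{BE}). Replace $z$ in $g$ by its projection on the ball of radius $\Lambda$. The equation becomes Lipschitz. Its solution $Y_t$ is a function of $W_t$ and of the values of $W$ at the earlier monitoring dates, and $Z_t$ is the gradient of this function in $W_t$. Shifting the present and future positions by $v$ changes $\xi$ by at most $Kk^2|v|$. By \eqref{rep} with $\alpha\le K$, the function is $\Lambda$-Lipschitz in $W_t$. So $|Z|\le\Lambda$ and the projection is inactive.

Now consider a block $[s,s+H]$ with $s/H$ an integer. Given $\cF_s$, the variable $Y_{s+H}$ is a $\Lambda$-Lipschitz function of $W_{s+H}$. Hence
\[
Y_{s+H}-\E_sY_{s+H}=\int_s^{s+H}Z^0\cdot dW,
\]
where $Z^0$ is a martingale bounded by $\Lambda$. Comparing with the equation,
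\[
\E_s\int_s^{s+H}|Z-Z^0|^2dt\le\E_s\Big(\int_s^{s+H}g(Y,Z)\,dt\Big)^2\le C\Lambda^4H^2 .
\]
Put $Z^\Delta=Z^0_{t_i}$ on $[t_i,t_{i+1})$. Orthogonality of martingale increments gives $\E_s\int_s^{s+H}|Z^0-Z^\Delta|^2dt\le\Lambda^2\Delta$. Sum over at most $1/H$ blocks, and add $4\Lambda^2H$ for an incomplete block.
\end{proof}

\subsubsection*{Estimators and the Newton step}

An \emph{estimator} is a randomized procedure which, given $(W_{t_0},\dots,W_{t_i})$, returns $(\hat Y_i,\hat Z_i)$ with $|\hat Y_i|\le2K$ and $|\hat Z_i|\le\Lambda$. It uses fresh randomness at each call. Calling it at every $t_i$ gives step processes $\hat Y$ and $\hat Z$.

We enlarge the filtration by revealing at $t_i$ the randomness used at $t_i$. The process $W$ remains a Brownian motion, and the norms of $(\cF_t)$-adapted processes do not change. Define
\[
\err=\big\|\,\br Z\,|\hat Y-Y|+|\hat Z-Z|\,\big\|_* .
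\]

Define step processes by
\[
\alpha=g_y(\hat Y,\hat Z),\qquad\beta=g_z(\hat Y,\hat Z),\qquad f=g(\hat Y,\hat Z)-\alpha\hat Y-\beta\cdot\hat Z .
\]
Let $\Q$ and $\Gamma$ be associated with $\beta$ and $\alpha$ as in Lemma \ref{lin}. Write $\E_i$ for conditioning on everything that happens strictly before $t_i$, and set
\[
F_i=\Gamma_{t_i,1}\,\xi+\int_{t_i}^1\Gamma_{t_i,s}f_s\,ds,\qquad\bar Y_i=\E_i^\Q F_i,\qquad\bar Z_i=\frac1\Delta\,\E^\Q_i\big[F_i\,(W^\Q_{t_{i+1}}-W^\Q_{t_i})\big].
\]
The last two quantities are functions of $(W_{t_0},\dots,W_{t_i})$. A continuation of this path under $\Q$ can be sampled exactly on the grid. For $j\ge i$, call the estimator at $t_j$, compute $\beta_j$, and move by $\beta_j\Delta$ plus a Gaussian increment.

The \emph{new estimator} $(\hat Y^+,\hat Z^+)$ replaces the two expectations by averages over $N$ independent continuations. It then projects the results on $[-2K,2K]$ and on the ball of radius $\Lambda$. Let $\err^+$ be its error.

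\begin{proposition}\label{newton}
There is $C_1\ge1$ such that, if $\err\le1$, both $\err^+$ and $\|\hat Y^+_0-Y_0\|_{\mathbb L^2}$ are at most
\[
C_1\err^2+\eta,\qquad\text{where }\eta=C_1\Lambda^3\Big(\Delta^{1/4}+\sqrt{d/(\Delta N)}\Big).
\]
\end{proposition}

\begin{proof}
Put $[V]^2=\max_i\|\E_i\int_{t_i}^1|V|^2dt\|_\infty$. Then
\[
[V]^2\le\|V\|_*^2\le[V]^2+\Delta\|V\|_\infty^2 .
\]
If $V$ is a step process whose value at $t_i$ depends only on $W$, then $\Delta\|V\|_\infty^2\le[V]^2$. The same relations hold under $\Q$. Since $\err\le1$ we have $\|\beta\|_*\le C$, so Lemma \ref{lin}(ii) lets us pass between $\PP$ and $\Q$.

(i) \emph{The value.} Write $g(Y,Z)=\alpha Y+\beta\cdot Z+f+r$. By \eqref{taylor} and $|\hat Y-Y|\le4K$,
\[
|r|\le C\big(\br Z|\hat Y-Y|+|\hat Z-Z|\big)^2 .
\]
Hence $|r|\le C\Lambda^2$ and $\E^\Q_i\int_{t_i}^1|r|\,ds\le C\err^2$. It\^o's formula for $\Gamma Y$ gives
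\begin{equation}\label{F}
F_i=Y_{t_i}+\int_{t_i}^1\Gamma_{t_i,s}Z_s\cdot dW_s^\Q-S_i,\qquad S_i=\int_{t_i}^1\Gamma_{t_i,s}r_s\,ds .
\end{equation}
Let $U_i=\E_i^\Q S_i=Y_{t_i}-\bar Y_i$. As $\Gamma\le e^K$, we have $|U_i|\le C\err^2$.

(ii) \emph{The integrand.} By \eqref{F}, $\bar Z_i=\Pi_i-V_i$, where
\[
\Pi_i=\frac1\Delta\E^\Q_i\int_{t_i}^{t_{i+1}}\Gamma_{t_i,s}Z_s\,ds,\qquad V_i=\frac1\Delta\E_i^\Q\big[S_i\,(W^\Q_{t_{i+1}}-W^\Q_{t_i})\big].
\]
On one step $|\Gamma-1|\le C\Lambda^2\Delta$. Jensen's inequality applied to $\Pi-Z^\Delta$, together with Lemma \ref{reg}, gives $\|\Pi-Z\|_*\le C\Lambda^3\Delta^{1/4}$.

Let $\varrho_j=\int_{t_j}^{t_{j+1}}\Gamma_{t_j,s}r_s\,ds$, so that $\E^\Q_{j+1}S_j=\varrho_j+e^{\alpha_j\Delta}U_{j+1}$. By Bessel's inequality,
\begin{align*}
\Delta|V_j|^2&\le\E^\Q_j\big(\varrho_j+e^{\alpha_j\Delta}U_{j+1}\big)^2-U_j^2\\
&\le\E^\Q_j\big[e^{2K\Delta}U_{j+1}^2+C\err^2|\varrho_j|+C\Lambda^4\Delta^2\big]-U_j^2 .
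\end{align*}
Sum over $j\ge i$ and apply $\E_i^\Q$. The terms in $U$ telescope, up to $C\err^4$. We obtain $\|V\|_*^2\le C\err^4+C\Lambda^4\Delta$. Therefore
\[
\|\bar Z-Z\|_*\le C\err^2+C\Lambda^3\Delta^{1/4}.
\]

(iii) \emph{Sampling.} Since $|F_i|\le C\Lambda^2$, the two averages have conditional mean square errors at most $C\Lambda^4/N$ and $C\Lambda^4d/(\Delta N)$. Also $\E_i|Y_t-Y_{t_i}|^2\le C\Lambda^4\Delta$ on $[t_i,t_{i+1})$. The projections do not increase the distances to $Y_t$ and $Z_t$.

In the term $\br Z|\hat Y^+-Y|$, use $\|Z\|_*\le C$ for the contribution of $U_i$, and $|Z|\le\Lambda$ for the other contributions. This proves the stated bound for the seminorm $[\,\cdot\,]$. The error process is bounded by $C\Lambda$, so passing to $\|\cdot\|_*$ adds only $C\Lambda\sqrt\Delta$. The bound on $\hat Y_0^+-Y_0$ follows from (i) and the sampling error.
\end{proof}

\begin{proof}[Proof of Theorem \ref{num}(i)]
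Newton's method needs a good starting point, which we find by continuation. Let $(Y^\lambda,Z^\lambda)$ be the solution for $(\lambda g,\lambda\xi)$. Lemma \ref{lin}(iii), with $r=(\lambda-\lambda')g(Y^{\lambda'},Z^{\lambda'})$, gives
\[
\|Y^\lambda-Y^{\lambda'}\|_\infty+\|Z^\lambda-Z^{\lambda'}\|_*\le C|\lambda-\lambda'| .
\]
So the error of a given estimator changes by at most $C_2|\lambda-\lambda'|$ when the target moves from $\lambda$ to $\lambda'$.

Put $\delta=1/(4C_1)$. Choose $1/\Delta$ and $N$, polynomial in $kd/\eps$, so that $\eta\le\min(\delta/4,c\eps)$ for a small constant $c$. The zero estimator is exact at $\lambda=0$. From an estimator with error at most $\delta/2$, increase $\lambda$ by at most $\delta/(2C_2)$ and perform one Newton step. The new error is at most $C_1\delta^2+\eta\le\delta/2$. After a bounded number of steps we reach $\lambda=1$.

After $n$ further steps, $2C_1\err\le\max(2^{-2^n},4C_1\eta)$. Thus $O(\log\log(1/\eps))$ steps in all give an estimate of $Y_0$ with root mean square error $O(c\eps)$. Undoing the scale and applying Chebyshev's inequality gives the required accuracy. One call of an estimator makes at most $N/\Delta$ calls of the previous one and polynomially many other operations. This gives the bound on the cost.
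\end{proof}

\subsection{Lower bounds}

\subsubsection*{Claims indexed by a tree}

From now on $t_j=j/k$ and $G_j=\sqrt k\,(W_{t_j}-W_{t_{j-1}})$. Let $(C_l)$ be finitely many disjoint closed cubes of $\R^d$, with centres $c_l$. Let $\chi_l:\R^d\to[0,1]$ be $\ell$-Lipschitz functions with disjoint supports, such that $\chi_l=1$ on $C_l$.

Consider a tree of depth at most $n\le k$ whose nodes are words $w$ in the letters $l$. Attach a payoff $f_w\in[-R,R]$ to each leaf, and set
\begin{equation}\label{tree}
\xi=\sum_{w\text{ leaf}}f_w\prod_{j\le|w|}\chi_{w_j}(G_j),\qquad A_w=\{G_j\in C_{w_j}\text{ for all }j\le|w|\}.
\end{equation}
At any point at most one term is nonzero. So $|\xi|\le R$, we have $\xi=f_w$ on $A_w$, and one evaluation reveals at most one payoff. Changing the $G_j$ one at a time shows that $\xi\in\mathcal C_k(R)$ as soon as $4R\ell n\sqrt k\le k^2$.

In both proofs we choose the payoffs at random. We may then fix the internal randomness of the algorithm.

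\subsubsection*{Conjugate points and error correction}

\begin{proof}[Proof of Theorem \ref{num}(ii)]
Take $[a,b]$, $h$ and $\kappa$ from Lemma \ref{alt}(ii). The functions $\lambda^{-2}g(y,\lambda z)$, $\lambda\ge1$, are locally bounded in $C^{1,1}$, so they converge locally in $C^1$. Hence $\lambda^{-2}\cL h(y,\lambda e)$ converges uniformly in $y\in[a,b]$ and $|e|=1$. So there are unit vectors $e(y)$ with $\cL h(y,\lambda e(y))\ge2\kappa\lambda^2$ for all $y\in[a,b]$ and all large $\lambda$. By Lemma \ref{two}(i) we can fix $\theta\in(0,1)$ such that, for these $y$ and $\lambda$,
\begin{equation}\label{gain}
\pm D_{\pm\theta}\big(y,\lambda e(y)\big)\ge\kappa\theta\lambda^2 .
\end{equation}

Let $\Psi_t$ be the flow of $\dot y=-g(y,0)$. Let $R$ bound $|\Psi_t(y)|$ for $t\le1$ and for $y$ within $1+\|h\|_\infty$ of $[a,b]$. Truncate $g$ far enough out that neither \eqref{gain} nor the solutions with $|\xi|\le R$ are affected.

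Two small parameters $\delta$ and $\eta$ will be chosen below, in this order and independently of $k$. The constants $c$, $C$ and $q$ depend on none of $\delta$, $\eta$ and $k$. Put $z(y)=\sqrt{\delta k}\,e(y)$, and let $k$ be large.

(i) \emph{One period.} Let $Y$ be any solution with $|\xi|\le R$. Let $y\in[a,b]$ and $s=\pm1$. On $[t_j,t_{j+1}]$ set
\[
\bar Y_t=y-g(y,z(y))(t-t_j)+z(y)\cdot(W_t-W_{t_j}),\qquad U_t=\theta h(\bar Y_t)-s\,(Y_t-\bar Y_t).
\]
Then $U=s(Y'-Y)$, where $Y'=\bar Y+s\theta h(\bar Y)$. The defect $D_t$ of $Y'$ is a function of $\bar Y_t$ with Lipschitz constant $C\delta k$, and it equals $D_{s\theta}(y,z(y))$ when $\bar Y_t=y$. By \eqref{gain},
\[
sD_t\ge\delta k\,\big(\kappa\theta-C|\bar Y_t-y|\big).
\]
Linearize, taking the difference quotient in $y$ at the integrand of $Y'$. That integrand is bounded by $C\sqrt{\delta k}$. So on this period $C^{-1}\le\Gamma\le C$ and $\|\beta\|_*\le C$. Moreover $\sup|\bar Y-y|$ is $O(\sqrt\delta)$ in every $\mathbb L^p$. Lemma \ref{lin}, with $r=-sD$, gives
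\begin{equation}\label{step}
U_{t_j}\le C\big(\E_{t_j}(U_{t_{j+1}}^+)^q\big)^{1/q}-c\delta+C\delta^{3/2}.
\end{equation}

(ii) \emph{The random claim.} Choose cubes of diameter at most $\eta$, whose standard Gaussian measures satisfy $p_l\le\eta^3$ and $\sum p_l\ge1-\eta$. Fix $y_\emptyset\in(a,b)$. A node $w$ is a leaf if $|w|=k$ or $y_w\notin(a,b)$. Otherwise $y_{wl}$ is the projection on $[a-1,b+1]$ of
\[
y_w-g(y_w,z(y_w))/k+\sqrt\delta\,e(y_w)\cdot c_l .
\]
The root receives a uniform sign $s_\emptyset$. Each edge is \emph{cut} independently with probability $\eta$. A child inherits the sign of its parent if its edge is not cut, and receives a fresh uniform sign otherwise. The payoff at a leaf is
\[
f_w=\Psi_{1-t_{|w|}}\big(y_w+\theta s_wh^+(y_w)\big).
\]
For large $k$, the claim \eqref{tree} belongs to $\mathcal C_k(R)$.

(iii) \emph{Every solution recovers the sign of the root.} Declare all leaves \emph{good}. Call a child \emph{faulty} if it is not good or its edge is cut. Declare an internal node good if its faulty children have total mass $\sum p_l$ at most $3\eta$.

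By induction, each node is good with probability at least $1-\eta$. Indeed, the faulty mass is a sum of independent terms, with mean at most $2\eta$ and variance at most $\eta^3$, and Chebyshev's inequality applies.

We claim that for each good $w$ and each solution $Y$,
\begin{equation}\label{claim}
s_w\,(Y_{t_{|w|}}-y_w)\ge\theta h(y_w)\qquad\text{on }A_w .
\end{equation}
If $w$ is a leaf, $\xi$ is constant on $A_w$. Compare $Y$ with the solution of the ordinary differential equation, for which $Z=0$. The linearization has bounded $\alpha$, so \eqref{rep} gives $Y_{t_{|w|}}=y_w+\theta s_wh^+(y_w)$ on $A_w$.

Let $w$ be a good internal node with $|w|=j$, and assume \eqref{claim} for its good children. Apply (i) on $A_w$ with $y=y_w$ and $s=s_w$, and write $\bar Y$ for $\bar Y_{t_{j+1}}$. If $G_{j+1}\in C_l$ and $wl$ is not faulty, then
\[
U_{t_{j+1}}\le C|\bar Y-y_{wl}|\le C\big(\eta+|\bar Y-y_w|^3\big),
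\]
where the cubic term accounts for the projection. The remaining event has conditional probability at most $4\eta$, and on it $U_{t_{j+1}}\le C+|\bar Y-y_w|^3$. By \eqref{step},
\[
U_{t_j}\le C\eta^{1/q}+C\delta^{3/2}-c\delta .
\]
This is negative if $\delta$ is small and then $\eta\le1/12$ is small. This proves \eqref{claim}.

Take $\eps<\theta h(y_\emptyset)$. An algorithm of accuracy $\eps$ then finds $s_\emptyset$ with probability at least $2/3-\eta\ge7/12$.

(iv) \emph{Evaluations do not recover it.} Only leaves of depth $k$ have random payoffs. When such a leaf is queried, reveal the edges from the leaf towards the root, up to and including the first cut edge, together with the fresh sign drawn there. This determines the answer, unless the path contains no cut. In that case call the query \emph{open}.

Before the first open query, everything revealed is independent of $s_\emptyset$. At that stage every revealed edge is cut or lies below a revealed cut edge. So a new path that contains a revealed edge is not open. A path that contains none is open with conditional probability $(1-\eta)^k$.

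With $N$ queries, the probability of finding $s_\emptyset$ is therefore at most $1/2+N(1-\eta)^k$. Hence $N\ge(1-\eta)^{-k}/12$.
\end{proof}

\subsubsection*{Optimality of the iterated logarithm}

\begin{proof}[Proof of Theorem \ref{num}(iii)]
(i) \emph{Laws that look alike.} Fix an even probability density $p$ in the Schwartz class, with $p(0)>0$, whose Fourier transform $\hat p$ is supported in $[-1,1]$. Let $\varsigma^2$ be its variance. The odd function $x|x|p(x)$ is not smooth, so its Fourier transform does not have compact support. Thus there is $\omega$, with $|\omega|\ge2$, such that
\[
\gamma_1=\varsigma^{-2}\int_0^\infty x^2p(x)\sin(\omega x)\,dx>0 .
\]
For $|\theta|\le1$ let $\nu^\theta(dx)=p(x)(1+\theta\sin\omega x)\,dx$. The characteristic function of $\nu^\theta$ equals $\hat p$ on $[-1,1]$. So $\nu^\theta$ is a probability with the same moments as $p$. However,
\[
\gamma(\theta):=\varsigma^{-2}\int(x^+)^2\,\nu^\theta(dx)=\tfrac12+\gamma_1\theta\in[0,1].
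\]

(ii) \emph{The random claim.} Take the cubes of the lattice of mesh $1/d$ that lie in $[-d^{1/8},d^{1/8}]^d$, and move each face inwards by $d^{-3}$. Their union has Gaussian measure at least $1-C/d$, and we can take $\ell=2d^3$. Use the full tree of depth $n$.

Each node carries a parameter $\theta_w\in[-1,1]$, and $\theta_\emptyset=\pm1$. Given $\theta_w$, draw $d$ independent variables of law $\nu^{\theta_w}$ and divide them by $\varsigma\sqrt d$, to form a vector $x_w$. Set
\[
\theta_{wl}=\psi\big(x_w\cdot c_l+d^{-1/8}\zeta_{wl}\big),
\]
where $\psi$ is the projection on $[-1,1]$ and the $\zeta_{wl}$ are independent with density $p$. The payoffs are $f_w=\theta_w$. For $k=d^3$, $n\le d$ and $d$ large, the claim \eqref{tree} belongs to $\mathcal C_k(1)$.

(iii) \emph{Few evaluations carry no information.} Let $m=\lfloor\varsigma d^{1/4}\rfloor$. For at most $m$ children of $w$, the conditional characteristic function of the arguments of $\psi$, given $\theta_w$, is
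\[
\prod_l\hat p(d^{-1/8}u_l)\ \prod_{i=1}^d\hat\nu^{\theta_w}\Big(\frac1{\varsigma\sqrt d}\sum_lu_lc_{l,i}\Big).
\]
The first product vanishes unless all $|u_l|\le d^{1/8}$. In that case every argument in the second product lies in $[-1,1]$. So the joint law of the parameters of any $m$ children does not depend on $\theta_w$.

It follows by induction on $j$ that, below a node of height $j$, the joint law of fewer than $m^j$ leaves does not depend on the parameter of that node. Indeed, fewer than $m$ children carry at least $m^{j-1}$ of these leaves, and by the induction hypothesis the parameters of the other children do not matter.

Summing over the possible sequences of queried leaves, we see that an algorithm making fewer than $m^n$ evaluations has the same output law for $\theta_\emptyset=1$ and $\theta_\emptyset=-1$.

(iv) \emph{The solution depends on the root.} Let $\rho_\gamma(F)=\gamma^{-1}\log\E e^{\gamma F}$ be the entropic value, with $\rho_0=\E$, and let $\mathcal N$ be standard Gaussian. Consider one period with terminal value $f(v\cdot G_j)$, where $|v|=1$ and $f$ is bounded, Lipschitz and nondecreasing. The entropic process with parameter $\gamma=|v^+|^2$ has an integrand $Z$ that is a nonnegative multiple of $v$. Hence $g(Z)=\frac\gamma2|Z|^2$, and this process is the solution. Its initial value is $\rho_\gamma(f(\mathcal N))$.

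Define
\[
f_n(\theta)=\theta,\qquad f_{j}(\theta)=\rho_{\gamma(\theta)}\big(f_{j+1}(\psi(\mathcal N))\big).
\]
We have $\partial_\gamma\rho_\gamma(F)=\int_0^1u\operatorname{Var}_{u\gamma}(F)\,du$, where $\operatorname{Var}_\lambda$ is the variance under the law tilted by $e^{\lambda F}$. For $|F|\le1$ and $\lambda\in[0,1]$, this variance lies between $e^{-2}\operatorname{Var}F$ and $1$. Therefore $c_0(\min f'_{j+1})^2\le f_j'\le1$ for an absolute $c_0\in(0,1)$, and
\begin{equation}\label{gap}
f_0(1)-f_0(-1)\ge2c_0^{2^n}.
\end{equation}

Given the payoffs, $Y_{t_j}$ is a constant $Y_w$ on $A_w$, where $|w|=j$. Let $e_j$ be the largest $\mathbb L^q$ norm of $Y_w-f_j(\theta_w)$ over such $w$, taken with respect to the randomness of the tree. Then $e_n=0$.

On the next period, compare $Y$ with the solution whose terminal value is $f_{j+1}(\psi(v\cdot G_{j+1}))$, where $v=x_w/|x_w|$. Inequality \eqref{stab} holds here with absolute $C$ and $q$. The quantities $|x_w|^2-1$ and $|x_w^+|^2-\gamma(\theta_w)$ are centred averages, so they are $O(d^{-1/2})$ in $\mathbb L^q$. The same then holds for $|v^+|^2-\gamma(\theta_w)$. On $\{G_{j+1}\in C_l\}$,
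\[
\big|\psi(v\cdot G_{j+1})-\theta_{wl}\big|\le\big|1-|x_w|\big|\,|v\cdot G_{j+1}|+|x_w|\,d^{-1/2}+d^{-1/8}|\zeta_{wl}| .
\]
The complement of the cubes contributes $O(d^{-1/q})$. Hence $e_j\le Ce_{j+1}+Cd^{-c_1}$, with $c_1=\min(1/8,1/q)$, and so $e_0\le C^nd^{-c_1}$ for a larger $C$.

(v) \emph{Conclusion.} Let $\eps'=\eps^{c_1/2}\ge\eps$, and let $n$ be the largest integer with $c_0^{2^n}\ge4\eps'$. Then $n$ is of order $\log\log(1/\eps)$. Since $d\ge1/\eps$, we have $e_0\le\eps'/100$ if $\eps_0$ is small.

By \eqref{gap}, an algorithm of accuracy $\eps$ finds $\theta_\emptyset$ with probability at least $2/3-1/100$, whichever value it takes. By (iii), it needs at least $m^n\ge d^{\,c\log\log(1/\eps)}$ evaluations.
\end{proof}

\subsubsection*{Comment on the scope of the results}

Theorem \ref{main} concerns bounded solutions of scalar equations. Its criterion remains necessary for uniqueness in any larger class of solutions, such as the classes defined by exponential moments in \cite{BEK}. We do not claim that it is sufficient there. Nor do we treat coefficients that are only continuous.

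In Theorem \ref{num}(ii), homogeneity at infinity serves only to provide unstable values of $z$ at every large magnitude, and we do not know whether it can be removed. The algorithm of Theorem \ref{num}(i) identifies the order of the cost; we have made no attempt to bring its constants down to a practical size.

\end{document}
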